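\documentclass[leqno,10pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\N}{\mathcal N}
\newcommand{\Sg}{\mathsf S}
\newcommand{\bg}{\mathbf g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ind}{\mathbf 1}

\title[Equilibrium fluctuations for potentials of finite and infinite range]{The linearized Boltzmann equation and Gaussian fluctuations for stable potentials and for potentials of infinite range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

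\begin{abstract}
We consider a classical gas at equilibrium in the low density limit, in dimension $d\geq2$. We prove that its fluctuation field converges, for all times, to the Gaussian process whose covariance solves the linearized Boltzmann equation. The result covers stable potentials of finite range, which may be attractive and non-radial. It also covers repulsive potentials of infinite range such as $|x|^{-s}e^{-|x|^p}$, with $s\geq2$ and $p>4(d-1)$. These are not truncated, and the limiting equation has no angular cutoff. The error on the covariance is $\e^{1-o(1)}$ in the first case and $\e^{1/2-o(1)}$ in the second.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Take about $\mu$ classical particles in a periodic box, interacting through a pair potential $\Phi(\cdot/\e)$, in the Boltzmann--Grad scaling $\mu\e^{d-1}=1$. As $\e\to0$, their empirical measure follows the Boltzmann equation. For short times this is due to Lanford \cite{Lanford} for hard spheres, and to \cite{King,GST,PSS} for potentials of finite range. Long times were reached by Deng, Hani and Ma \cite{DHM} for hard spheres, and in \cite{DJW,OAI1} for potentials of finite range.

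At equilibrium the interesting object is the next order, the fluctuation field. It should be Gaussian, with a covariance given by the linearized Boltzmann equation \cite{BLLS,Spohn}. For hard spheres and arbitrary times, the covariance was obtained in \cite{BGS} for $d=2$ and in \cite{BGSS1} for $d\geq3$, and the Gaussian limit in \cite{BGSS2}; see \cite{OAI2} for hard spheres out of equilibrium. Le Bihan \cite{LB1} proved the convergence of the covariance without billiard theory, with the aim of reaching other interactions. His error is a negative power of $\log|\log\e|$, for times $o((\log|\log\e|)^{1/3})$. In \cite{LB2} he obtained the covariance for radial, repulsive, compactly supported potentials. He also derived equations without cutoff in dimension $3$, from power laws truncated at a radius $o((\log\log\mu)^{1/6})$.

Much less is known for a fixed potential of infinite range, where all the particles interact at all times. The closest earlier result is that of Ayi \cite{Ayi}. It concerns one tagged particle, hence the linear equation, and requires a triple exponential decay. See also \cite{ET} for a tagged particle in a background that does not interact with itself.

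Here we extend the theorem of \cite{BGSS1,LB1}, together with the Gaussian limit, to stable potentials of finite range and to a class of untruncated potentials with a single exponential decay. We are not aware of an earlier derivation of the linearized equation from a fixed potential of infinite range.

\subsection{Definition of the system}
Let $d\geq2$, $\Lambda=\R^d/\mathbb Z^d$ and $\mathbb D=\Lambda\times\R^d$. The potential $\Phi$ is even and satisfies one of the following assumptions.

\smallskip
\noindent\textbf{(F) Finite range.} $\Phi$ vanishes outside the unit ball. It is the hard core potential, or it is $C^2$ on $\R^d$, or it is $C^2$ on $\R^d\setminus\{0\}$ and tends to $+\infty$ at $0$. It is stable: for some $B\geq0$ and all $n$ and $x_1,\dots,x_n$, one has $\sum_{i<j}\Phi(x_i-x_j)\geq-Bn$.

\smallskip
\noindent\textbf{(I) Infinite range.} $\Phi$ is positive and $C^3$ on $\R^d\setminus\{0\}$. For some $p>4(d-1)$ and $C,c>0$,
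\begin{equation}\label{hypI}
-x\cdot\nabla\Phi\geq2\Phi,\qquad |\nabla^j\Phi|\leq C\big(|x|^{-1}+|x|^{p-1}\big)^j\Phi\quad(j\leq3),\qquad \Phi\leq Ce^{-c|x|^p}\quad(|x|\geq1).
\end{equation}
An example is $\Phi(x)=|x|^{-s}e^{-|x|^p}$ with $s\geq2$.

\smallskip
Particles $z_i=(x_i,v_i)\in\mathbb D$ follow the flow of the Hamiltonian
\[
\HH_n=\frac12\sum_{i=1}^n|v_i|^2+\sum_{i<j}\sum_{k\in\mathbb Z^d}\Phi\Big(\frac{x_i-x_j+k}\e\Big).
\]
For the hard core this means elastic reflection, and the flow is defined almost everywhere \cite{Alexander}. We write $\omega$ for a configuration, $\N$ for its number of particles, and $\omega_t=(z_i(t))_i$ for its evolution. The grand canonical Gibbs measure $\PP$, with expectation $\E$, is the normalization of $\sum_{n\geq0}\nu_n$, where
\[
d\nu_n=\frac{\mu^n}{n!}\,\frac{e^{-\HH_n}}{(2\pi)^{nd/2}}\,dz_1\cdots dz_n .
\]
It is stationary and translation invariant. Given the positions, the velocities are independent with density $M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$. We put $\lambda:=\mu\e^{d-1}$ and define the fluctuation field
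\[
\zeta_\e^t(h):=\mu^{-1/2}\Big(\sum_ih(z_i(t))-\E\sum_ih(z_i)\Big).
\]

\subsection{Convergence to the linearized Boltzmann equation}
Let $u=v-v_*$ and $b\in u^\perp$. Consider the two-body motion $\ddot q=-2\nabla\Phi(q)$ such that $q(t)-b-tu\to0$ as $t\to-\infty$. For almost all $(u,b)$ it has a final velocity $u'$. We set $v'=(v+v_*+u')/2$, $v_*'=(v+v_*-u')/2$ and
\begin{equation}\label{defL}
\LL g(v):=\int_{\R^d}\int_{u^\perp}\big(g(v')+g(v_*')-g(v)-g(v_*)\big)\,|u|\,M(v_*)\,db\,dv_* .
\end{equation}
Under (I) the total cross-section is infinite, and the four terms cannot be integrated separately.

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the scalar product and the norm of $L^2_M:=L^2(\mathbb D,M\,dz)$. The linearized Boltzmann equation is
\begin{equation}\label{LB}
\partial_t\bg+v\cdot\nabla_x\bg=\lambda\LL\bg,\qquad \bg_0=g .
\end{equation}
Solutions are taken in $C(\R_+;L^2_M)$, in the weak sense. The test functions are locally Lipschitz and grow at most polynomially in $v$, together with their first derivatives. We shall check that there is a unique solution $\bg_t=\Sg(t)g$, and that $\Sg(t)$ is a contraction.

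\begin{theorem}\label{main}
Assume {\rm(F)} or {\rm(I)}, and $\mu\e^{d-1}=1$. For all $g,h\in L^2_M$ and $t\geq0$,
\[
\E\big[\zeta^t_\e(h)\zeta^0_\e(g)\big]\underset{\e\to0}\longrightarrow\langle h,\Sg(t)g\rangle .
\]
Moreover, for $0\leq t_1\leq\dots\leq t_k$ and $h_1,\dots,h_k\in L^2_M$, the vector $(\zeta_\e^{t_j}(h_j))_{j\leq k}$ converges in law to the centered Gaussian vector with covariances $\langle h_j,\Sg(t_j-t_i)h_i\rangle$, $i\leq j$.
\end{theorem}

For smooth test functions the error is a power of $\e$.

\begin{theorem}\label{quant}
{\rm(i)} Assume {\rm(F)}. There are $C,\e_0>0$, depending only on $d$ and $B$, such that for $\e<\e_0$ and $\lambda,T\geq1$ with $\lambda T\leq|\log\e|^{1/2}$,
\[
\sup_{t\in[0,T]}\Big|\E\big[\zeta^t_\e(h)\zeta^0_\e(g)\big]-\langle h,\Sg(t)g\rangle\Big|\leq\e\,e^{C\lambda T|\log\e|^{1/2}}\,\|h\|_\infty\sum_{j=0}^2\|\nabla_x^jg\|_\infty .
\]
{\rm(ii)} Assume {\rm(I)} and $\lambda=1$. For fixed $T,\alpha>0$ and $g,h\in C^2_b(\mathbb D)$, the left-hand side is $O(\e^{1/2-\alpha})$.
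\end{theorem}

\begin{remark}
In (i) the error is $\e^{1-o(1)}$ when $\lambda T=o(|\log\e|^{1/2})$. The exponent $1$ is optimal, already for hard spheres at $t=0$, because $\E\N/\mu-1$ is then of order $\e$. Since the constants do not depend on the shape of $\Phi$, a rescaling shows that (i) also applies to nonnegative potentials truncated at any radius $R$ with $R^{d-1}=o(|\log\e|^{1/2})$.
\end{remark}

\begin{remark}
One would like to have Theorem \ref{main} for the pure power laws $|x|^{-s}$, $s>d-1$. We do not prove this. Our method requires that one additional particle disturb only a small part of the gas, and heuristically this fails when the decay is slower than $e^{-|x|^{d-1}}$. The exponents $p\leq4(d-1)$ and attractive tails of infinite range are also left open.
\end{remark}

\noindent\textbf{Notations.} We put $L:=|\log\e|$, $V:=2\sqrt L$ and $w(v):=1+|v|^2$. For $z=(x,v)$, free flight is $z^s:=(x+sv,v)$. A quantity is \emph{negligible} if it is $O(\e^K)$ for every $K$.

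In Sections \ref{sec:eq}--\ref{sec:main} we work under the hypotheses of Theorem \ref{quant}(i), and the constants $C,c$ depend only on $d$ and $B$. The letter $\A$ stands for $e^{C\lambda TV}$, with a constant $C$ that may change from line to line. It absorbs all powers of $\lambda$, $T$ and $L$.

\subsection{Strategy of the proof}
An integration by parts expresses the covariance through the mean response of $\sum_ih(z_i(t))$ to the addition of one particle at time $0$. We study this response directly, without iterating the BBGKY hierarchy. Two estimates are needed.

First, outside a negligible event, the added particle changes at most $\A$ trajectories. Indeed the original and the perturbed trajectory are both typical for the Gibbs measure, so a short time clustering estimate applies to both on every time window.

Second, two added particles leaving a collision produce damages that do not meet, except with probability $\e\A$. We obtain a closed inequality for this probability by looking at the first collision of either particle. A Galilean boost then replaces the usual geometric study of recollisions, so nothing is assumed on the scattering angle. When the damages do not meet the responses add up, and this gives the linearized equation.

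Under (I) we compare the gas with the one truncated at a radius $R$, which is a small power of $L$. Their trajectories stay extremely close during a time $\e^\alpha$. To reach times of order one, we show that the observable evolved by the truncated flow is insensitive in $L^2$ to tiny displacements, and we sum the errors by stationarity.

Several ingredients are borrowed. The clustering tree for two superposed dynamics comes from \cite{BGSS1,LB1}, and we use it in the spirit of disagreement percolation \cite{BM}. Normal approximation through the addition of one point is a standard method for point processes \cite{LPS}. The splitting into subsystems in Lemma \ref{stab} follows the classical arguments bounding collision numbers, as in \cite{Vaserstein}.

Section \ref{sec:eq} collects preliminary facts. The two estimates are proved in Sections \ref{sec:clust} and \ref{sec:rec}. Section \ref{sec:main} concludes under (F), and Section \ref{sec:inf} under (I).

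\section{Equilibrium estimates and binary collisions}\label{sec:eq}

\subsection{Molecules}
We write $Y\perp\omega$ if every particle of $Y$ is at distance more than $\e$ from every particle of $\omega$. The \emph{molecules} of $\omega$ are its connected components for the relation $|x_i-x_j|\leq\e$. A \emph{monomer} is a molecule with one particle. The energy is additive over molecules, so for $\Psi\geq0$ the definition of $\PP$ gives
\begin{equation}\label{palm}
\E\sum_{\substack{Y\subset\omega,\ |Y|=k\\ Y\perp\omega\setminus Y}}\Psi(Y,\omega\setminus Y)=\int\nu_k(dY)\,\E\big[\ind_{Y\perp\omega}\Psi(Y,\omega)\big].
\end{equation}

Stability holds on the torus with the same $B$, as one sees by repeating a configuration periodically. Hence $\E\,2^\N\leq e^{C\mu}$ and $\E\N^k\leq C_k\mu^k$. Counting the $k^{k-2}$ spanning trees, we also get
\begin{equation}\label{mol}
\nu_k(Y\text{ is a molecule})\leq C\mu(C\lambda\e)^{k-1}.
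\end{equation}
Thus the particles that are not monomers have density at most $C\mu\lambda\e$.

By the convergence of the Mayer expansion at small activity (\cite[Chapter 4]{Ruelle}, \cite{PU}), the correlation functions of the positions satisfy $\rho_1=\mu(1+O(\lambda\e))$ and $\int|\rho_2(x,y)-\rho_1^2|\,dy\leq C\mu\lambda\e$. Therefore
\begin{equation}\label{static}
\big|\E[\zeta^0_\e(g)\zeta^0_\e(h)]-\langle g,h\rangle\big|\leq C\lambda\e\,\|g\|\,\|h\| .
\end{equation}
This uses only stability and $\int|e^{-\Phi}-1|<\infty$, so it also holds under (I).

For hard spheres, the data with undefined flow form a null set which is invariant under the flow, translations and Galilean boosts. It is then null for all the measures used below, and we ignore it.

\subsection{Contacts with a free line}
Fix $z=(x,v)$. A \emph{contact} is a pair $(s,j)$ such that $|x_j(s)-x-sv|=\e$, where the gas evolves without $z$. We then write $z_j(s)=z_*=(x+sv+\e\eta,v_*)$ with $\eta\in\mathbb S^{d-1}$.

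\begin{lemma}\label{contact}
Almost surely the contacts in $[0,T]$ are finite in number, transversal, and occur at distinct times. For $\Psi\geq0$, the sum over contacts with monomers satisfies
\begin{equation}\label{rice}
\E\sum\Psi(s,z_*,\omega_s\setminus z_*)=\lambda\int_0^Tds\int|(v-v_*)\cdot\eta|\,M(v_*)\,\E\big[\ind_{z_*\perp\omega}\Psi(s,z_*,\omega)\big]\,d\eta\,dv_* .
\end{equation}
The expected number of other contacts is at most $C\lambda^2T\e(1+|v|)$. Finally,
\begin{equation}\label{tube}
\PP\big(\exists j,\ \exists s\in[0,t]:\ |x_j(s)-x-sv|\leq2\e\big)\leq C\lambda\big(\e+t(1+|v|)\big).
\end{equation}
\end{lemma}

\begin{proof}
By translation invariance we may translate $z$ and $\Psi$ together and average over $x\in\Lambda$. For fixed $\omega$ and $j$, the map $(s,\eta)\mapsto x_j(s)-sv-\e\eta$ is Lipschitz, with Jacobian $\e^{d-1}|(v-v_j(s))\cdot\eta|$. The area formula gives finiteness and transversality for almost every $x$, and turns the sum over contacts into an integral in $(s,\eta)$. The times are distinct because two different spheres meet in a set of zero area. Stationarity, \eqref{palm} and \eqref{mol} now give \eqref{rice} and the bound on the other contacts. For \eqref{tube}, count the particles initially in the ball of radius $2\e$ and the crossings of its boundary.
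\end{proof}

\subsection{Binary collisions}
A pair $z=(x,v)$, $z_*=(x+\e\eta,v_*)$ is \emph{incoming} if $(v-v_*)\cdot\eta>0$, and \emph{outgoing} if $(v-v_*)\cdot\eta<0$. Put
\[
d\Sigma:=((v-v_*)\cdot\eta)_+M(v)M(v_*)\,d\eta\,dv\,dv_* .
\]
An isolated incoming pair interacts during a time $\e\tau$, where $\tau=\tau(v-v_*,\eta)$. It leaves as an outgoing pair $z'=(x',v')$, $z_*'=(x'+\e\eta',v_*')$.

The two-body flow preserves the measure $e^{-\Phi(q)}M(v)M(v_*)\,dq\,dv\,dv_*$, whose incoming flux through $\{|q|=1\}$ is $\Sigma$. The trajectory pieces inside the ball are disjoint, and $\Phi\geq-2B$. Weighting by a power of the energy, we obtain
\begin{equation}\label{tau}
\int(1+\tau)\big(w(v)+w(v_*)\big)^k\,d\Sigma\leq C_k .
\end{equation}
The map $(v,v_*,\eta)\mapsto(v',v_*',-\eta')$ preserves $\Sigma$. It is an involution, because $-q(\tau-t)$ is a two-body trajectory whenever $q(t)$ is. Since $|u|\,db=(u\cdot\eta)_+d\eta$, for polynomially bounded $f$ and $g$ we have, with the usual abbreviations,
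\begin{equation}\label{sym}
\langle f,\LL g\rangle=\int f\,(g'+g_*'-g-g_*)\,dx\,d\Sigma=-\frac14\int(f'+f_*'-f-f_*)(g'+g_*'-g-g_*)\,dx\,d\Sigma .
\end{equation}

A pair is \emph{fast} if $|v|^2+|v_*|^2>V^2$, and \emph{slow} otherwise. Fast pairs have $\Sigma$-measure $O(\e)$, even with a polynomial weight.

To remove the time delay, we move the outgoing particles backward by free flight:
\[
\hat z:=(z')^{-\e\tau},\qquad\hat z_*:=(z_*')^{-\e\tau}.
\]
Their positions differ from $x$ by vectors that do not depend on $x$. For slow pairs these vectors have length at most $C\e V(1+\tau)$.

The collision is \emph{clean} in $\omega$ if, for $0\leq s\leq\e\tau$, the colliding pair and the points $\hat z^s,\hat z_*^s$ stay at distance more than $\e$ from $\omega_s$. Apply \eqref{tube} to these two lines and to the center of mass. For slow pairs this gives
\begin{equation}\label{clean}
\PP(\text{the collision is not clean})\leq C\lambda\e V(1+\tau).
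\end{equation}

\subsection{The linearized equation with cutoff}
\begin{lemma}\label{semi}
Under {\rm(F)}, for any $\lambda\geq1$, equation \eqref{LB} has a unique solution and $\Sg(t)$ is a contraction of $L^2_M$. If $|g|+|\nabla_xg|\leq w$, then $|\bg_t|+|\nabla_x\bg_t|\leq Ce^{C\lambda t}w$. If also $|\nabla_vg|\leq w$, then $|\nabla_v\bg_t|\leq Ce^{C\lambda t}w^2$.
\end{lemma}

\begin{proof}
Write $\LL=\mathcal K-\nu(v)$, where $\nu$ comes from the term $g(v)$, with $|b|\leq1$. Let $|\mathcal K|$ be $\mathcal K$ with all signs positive. Since $w'+w_*'=w+w_*$, for integers $k\geq1$,
\[
|\mathcal K|w^k-\nu w^k\leq C\int|v-v_*|\big((w+w_*)^k-w^k+w_*^k\big)M(v_*)\,dv_*\leq C_kw^k .
\]
Hence, for $|g|\leq w^k$, the Duhamel series around the damped transport is dominated by the supersolution $e^{C_k\lambda t}w^k$. Its sum solves \eqref{LB} along characteristics, and its $L^2_M$ norm decreases by \eqref{sym}. This defines $\Sg(t)$ by density. The bound on $\nabla_x\bg_t$ follows from translation invariance.

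For $|u|\leq1$, the function $\bg_t(x+tu,v+u)$ solves \eqref{LB} with $M(v_*)$ replaced by $M(v_*+u)$. Its difference with $\bg_t$ thus solves \eqref{LB} with a source bounded by $C\lambda|u|e^{C\lambda t}w^2$. This gives the bound on $\nabla_v\bg_t$. The same bounds hold for the adjoint equation. Its solutions are therefore admissible test functions, which proves uniqueness.
\end{proof}

\section{Clustering estimates}\label{sec:clust}

In this section we bound the number of trajectories affected by a local change of the initial data. Particles keep their labels, and added particles receive new ones.

\begin{prop}\label{apriori}
There are a number $1\leq n_*\leq\A$ and a set of \emph{good} configurations, invariant under translations and velocity reversal, with the following properties. Its complement has negligible probability. Suppose that $\omega$ and $\omega'$ are good, and that $\omega'$ is obtained from $\omega$ by adding a molecule $Y\perp\omega$ or by changing the state of one particle. Then, for $|s|\leq T$, the configurations $\omega_s$ and $\omega_s'$ differ on at most $n_*$ labels.
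\end{prop}

Call a configuration $Y$ \emph{$\theta$-linked} if $Y=Y_1\cup Y_2$, where $Y_1,Y_2$ are unions of molecules of $Y$, possibly overlapping, such that the following graph on $Y$ is connected. Two particles are joined if they belong to the same $Y_a$ and come within distance $\e$ during $[0,\theta]$, when $Y_a$ evolves alone.

\begin{lemma}\label{linked}
One has $\nu_k(Y\text{ is $\theta$-linked})\leq C\mu\big(C\lambda(\e+\theta)\big)^{k-1}$.
\end{lemma}

\begin{proof}
Fix the labels of $Y_1$ and $Y_2$, in one of at most $3^k$ ways. Go through the edges in the order of their first contact times, breaking ties by a fixed rule, and keep those that create no cycle. This gives a spanning tree with times $t_1\leq\dots\leq t_{k-1}$. Its first $r$ edges have time $0$ and span the molecules. The other $q=k-1-r$ edges have positive times. We use as variables one position, the velocities, and the initial relative positions $y_1,\dots,y_{k-1}$ along the edges.

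The first $r$ edges can be chosen in at most $k^{2r}/r!$ ways, and they impose $|y_l|\leq\e$. Together with the velocities, $y_1,\dots,y_r$ determine $H:=\HH_k(Y)+Bk$. This is the sum over the molecules $X$ of the nonnegative numbers $\HH(X)+B|X|$. So, when disjoint unions of molecules evolve separately, their total kinetic energy is at most $H$ at all times.

Let $l>r$, and fix the first $l-1$ edges and $y_1,\dots,y_{l-1}$. Before time $t_l$ the components of this forest do not interact, in either dynamics. Their trajectories are therefore known up to translations. If the $l$-th edge joins $i$ and $j$ in the dynamics of $Y_a$, parametrize $y_l$ by $t_l$ and the contact direction. The Jacobian is at most $\e^{d-1}|v_i(t_l)-v_j(t_l)|$. Summing over $i,j,a$ and integrating the direction gives at most
\[
C\e^{d-1}k(k+H)\,dt_l .
\]

We integrate $y_{k-1},\dots,y_{r+1}$ in this order. The ordered times give $\theta^q/q!$. Moreover
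\[
(k+H)^qe^{-\HH_k}\leq C^kk^qe^{-H/2}\leq C^kk^qe^{-\sum_i|v_i|^2/4}.
\]
The measure to be estimated is thus at most
\[
\frac{\mu^k}{k!}\,C^kk^{2(k-1)}\sum_{r+q=k-1}\frac{\e^{dr}(\e^{d-1}\theta)^q}{r!\,q!}=\mu\,\frac{C^kk^{2(k-1)}}{k!\,(k-1)!}\big(\lambda(\e+\theta)\big)^{k-1}.
\]
Stirling's formula concludes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Take $\theta=c/\lambda$ with $c$ small, and $m=L\log L$. We call $\omega$ good if, for every integer $0\leq j\leq T/\theta$, no union of molecules of $\omega_{j\theta}$ with at least $m$ particles is $\theta$-linked, and if the same holds after reversing the velocities of $\omega$. By stationarity, \eqref{palm} and Lemma \ref{linked}, this fails with probability at most $C\lambda T\mu e^{-m}$, which is negligible.

It suffices to treat $s\geq0$. Say that a label is \emph{damaged} at time $s$ if its molecule is not the same in $\omega_s$ and $\omega_s'$, or if it is absent from one of them. Molecules are linked, so at most $2m$ labels are damaged at time $0$.

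Suppose that $n$ labels are damaged at time $j\theta$. In each flow, call \emph{clusters} the connected components of the graph joining the particles that come within distance $\e$ during $[j\theta,(j+1)\theta]$. A cluster evolves alone and is linked, so it has fewer than $m$ particles. Call it \emph{tainted} if it contains a label damaged at time $j\theta$. The tainted clusters of the two flows contain at most $2nm$ labels.

The other clusters are, at time $j\theta$, unions of molecules common to both configurations. Join two of them when they share a label, and let $Y$ be the union of a maximal connected family. Then $Y$ is linked: take for $Y_1$ and $Y_2$ the unions of its clusters from the first and from the second flow. So $|Y|<m$. If $Y$ meets no tainted cluster, then $Y_1=Y_2=Y$. In that case $Y$ evolves alone in both flows from the same data, and it stays undamaged during the window.

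The sets $Y$ are disjoint. Hence at most $2nm+2nm^2\leq4m^2n$ labels are damaged during the window. We may take $n_*=2m(4m^2)^{T/\theta+1}\leq e^{C\lambda T\log L}$.
\end{proof}

By \eqref{palm}, the event that $\omega\cup Y$ is not good is also negligible after integration over the molecules $Y\perp\omega$. By Cauchy--Schwarz, this remains true with polynomial weights in the velocities and in the number of particles.

\section{Estimation of recollisions}\label{sec:rec}

We give each particle a color, which has no effect on the motion. The particles of $\omega$ are white, and added particles are red unless stated otherwise. A white particle turns red just after the first time it belongs to the same molecule as a red one. The colors will be needed in Section \ref{sec:inf}. States, including colors and hard sphere velocities, are left continuous in time.

For a set $Y$ of added particles, let $\mm_s(Y)$ be the set of molecules of $(\omega\cup Y)_s$, with their labels and colors. The \emph{damage} of $Y$ is the symmetric difference
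\[
\Delta_s(Y):=\mm_s(Y)\,\triangle\,\mm_s(\emptyset).
\]
We say that $z_1$ and $z_2$ \emph{interfere} in $\omega$ before $t$ if, for some $s\in(0,t]$, a particle of $\Delta_s(z_1)$ is within distance $\e$ of a particle of $\Delta_s(z_2)$. Making $z_1$ white can only reduce the set of positions occupied by its damage. Define
\[
p_t(z_1,z_2):=\PP\big(z_1\perp\omega,\ z_2\perp\omega,\ \text{$z_1$ and $z_2$ interfere before $t$}\big),\qquad q_t:=\int p_t(z',z_*')\,d\Sigma .
\]
The function $p_t$ is translation invariant. By conservation of the flux, $q_t$ is its integral over the outgoing pairs, with the weight $|(v-v_*)\cdot\eta|M(v)M(v_*)$. The aim of this section is the following bound.

\begin{prop}\label{reco}
One has $q_T\leq\e\A$.
\end{prop}

\subsection{Superposition of damages}
\begin{lemma}\label{add}
Let $z_1,z_2\perp\omega$ have any colors. Assume that they are at distance more than $\e$ or form an outgoing pair. If they do not interfere before $t$, then, as multisets,
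\begin{equation}\label{addeq}
\mm_s(\{z_1,z_2\})+\mm_s(\emptyset)=\mm_s(z_1)+\mm_s(z_2),\qquad0<s\leq t .
\end{equation}
\end{lemma}

\begin{proof}
For small $s>0$ the two particles are free monomers, and \eqref{addeq} holds. If it holds at time $s$, it holds slightly later, since each molecule of the four configurations evolves alone for a short while.

Suppose that it holds on $(0,s)$. By left continuity, the corresponding identity between multisets of particles holds at time $s$. Now $\mm_s(z_a)$ is obtained from $\mm_s(\emptyset)$ by removing some molecules and inserting others. The molecules involved for $a=1$ are at distance more than $\e$ from those involved for $a=2$. Performing both changes therefore gives connected sets at mutual distance more than $\e$. Their union is $(\omega\cup\{z_1,z_2\})_s$, so they are its molecules. This is \eqref{addeq} at time $s$.
\end{proof}

\subsection{The first collision}
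Let $I(z_1,z_2)=1$ if $z_1^s$ and $z_2^s$ are within distance $\e$ for some $s\in(0,T]$, and $I(z_1,z_2)=0$ otherwise.

\begin{lemma}\label{renew}
For $t\leq T$ and $|v_1|,|v_2|\leq V$,
\begin{equation}\label{reneq}
p_t(z_1,z_2)\leq I(z_1,z_2)+C\lambda^2TV\e+\lambda\sum_{a=1}^2\int_0^tds\int((v_a-v_*)\cdot\eta)_+M(v_*)\,K\,d\eta\,dv_* .
\end{equation}
Here $z=z_a^s$ collides with the partner $z_*$ of parameters $(\eta,v_*)$, and $y=z_{3-a}^s$ is the other particle. For a fast pair $K=1$. For a slow pair,
\[
K=\sum_{\tilde z\in\{\hat z,\hat z_*,z_*\}}p_{t-s}(\tilde z,y)+p_{t-s}(z',z_*')+C\lambda\e V(1+\tau)+\ind_{\{\operatorname{dist}(z,y)\leq C\e V(1+\tau)\}} .
\]
\end{lemma}

\begin{proof}
Assume $I=0$. Until one of the two free lines has a contact with the gas, each damage consists of the added particle alone, and there is no interference. Contacts with larger molecules account for the second term of \eqref{reneq}. For contacts with a monomer $z_*$ we use \eqref{rice}, dropping the condition that the contact is the first one. It remains to bound by $K$ the probability that $z$ and $y$ interfere in $\omega\cup z_*$ before $t-s$, where $\omega$ has law $\PP$ and $z_*$ is white.

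Let the pair be slow. We may assume that the collision is clean, and that during $[0,\e\tau]$ the free line of $y$ stays at distance more than $\e$ from the gas and from the colliding pair. By \eqref{tube} and \eqref{clean}, this costs the last two terms of $K$. We may also assume that $z'$ and $z_*'$ do not interfere in $\omega_{\e\tau}$, and that none of $\hat z,\hat z_*,z_*$ interferes with $y$ in $\omega$, before $t-s$. By stationarity, this costs the other terms.

Let $\Delta$ denote damages in $\omega$. By Lemma \ref{add}, the damage of $y$ in $\omega\cup z_*$ is $\Delta(y)$. The damage of $z$ in $\omega\cup z_*$ is contained in $\Delta(\{z,z_*\})\cup\Delta(z_*)$. Up to time $\e\tau$, the set $\Delta(\{z,z_*\})$ is the colliding pair. Afterwards it equals $\Delta(\hat z)\cup\Delta(\hat z_*)$, again by Lemma \ref{add}. All these sets stay at distance more than $\e$ from $\Delta(y)$, so there is no interference.
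\end{proof}

\subsection{Proof of Proposition \ref{reco}}
Write $q_t$ as an integral over outgoing pairs $z_1=(0,v_1)$, $z_2=(\e\eta_0,v_2)$. At a cost $O(\e)$, restrict it to $|v_1|,|v_2|\leq V$, and bound the flux factor by $2V$. Then iterate \eqref{reneq} on the three terms $p_{t-s}(\tilde z,y)$ only.

We obtain a sum over \emph{histories} of two lines. A history with $k$ jumps consists of $(v_1,v_2,\eta_0)$, times $s_1<\dots<s_k$, and the following data for each jump: the line that jumps, the parameters $(\eta_j,v_{*j})$, and one of the three choices of $\tilde z$. If $v_j^-$ is the velocity of that line before the jump, the weight of the history is
\begin{equation}\label{weight}
2V\,M(v_1)M(v_2)\prod_{j=1}^k\lambda\big((v_j^--v_{*j})\cdot\eta_j\big)_+M(v_{*j}),
\end{equation}
and all its collisions are slow.

By the invariance of $\Sigma$, a slow jump sends a velocity density bounded by $M$ to one bounded by $C\lambda VM$. So, when the times, $\eta_0$ and the discrete choices are fixed,
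\begin{equation}\label{dom}
\text{the two current velocities have density at most }2V(C\lambda V)^k\,M\otimes M .
\end{equation}
This stays true without the outgoing condition, and with $V$ replaced by $2V$ in the cutoffs. The ordered times give a factor $T^k/k!$, so the remainder of the iteration tends to zero.

By \eqref{dom} and \eqref{tau}, the fast pairs and the terms $C\lambda^2TV\e$ and $C\lambda\e V(1+\tau)$ contribute at most $\e\A$. The terms $p_{t-s}(z',z_*')$ contribute at most $C\lambda V\int_0^te^{C\lambda Vs}q_{t-s}\,ds$.

The two indicator functions remain. Add a vector $u$, with $|u|\leq1/V$, to $v_2$ and to the velocities of all the partners of the second line. By Galilean invariance, this does not change the relative velocities or the collision durations. It leaves the first line fixed, and shifts the second one by $su$ at time $s$. It preserves Lebesgue measure, and changes each Maxwellian in \eqref{weight} by a bounded factor. We may therefore replace each indicator by its average over $u$. The price is a factor $C^{k+3}$ and the relaxation of the constraints allowed in \eqref{dom}.

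For $u$ uniform in the ball of radius $1/V$, any $x\in\Lambda$ and $s\leq3T\leq2V$,
\begin{equation}\label{boost}
\operatorname{Prob}\big(|x-su|\leq r\big)\leq C\min\big(1,(rV/s)^d\big).
\end{equation}
The integral of the right-hand side over $s$ is at most $CrV$. Taking $r=C\e V(1+\tau)$ and using \eqref{tau}, we see that the last term of $K$ contributes at most $\e\A$.

The term $I$ after $k\geq1$ jumps requires that the two lines, continued freely, come within distance $\e$ at some time in $[s_k,2T]$. The same holds for $k=0$ with $s_0:=1/(4V)$, because an outgoing pair must go around the torus to meet again. The lines then remain within distance $2\e$ for a time $\e/(5V)$. By \eqref{boost}, the average over $u$ is at most
\[
\min\Big(1,\frac{CV}\e\int_{s_k}^\infty\Big(\frac{\e V}s\Big)^dds\Big)\leq CV^{d+1}\min\Big(1,\frac\e{s_k}\Big).
\]
After integration in $s_k$ when $k\geq1$, these terms also sum to at most $\e\A$.

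Altogether,
\[
q_t\leq\e\A+C\lambda V\int_0^te^{C\lambda V(t-s)}q_s\,ds .
\]
Gronwall's lemma, applied to $e^{-C\lambda Vt}q_t$, concludes the proof. \qed

\section{Treatment of the principal part}\label{sec:main}

For a function $F$ of the configuration, put $D_zF(\omega):=\ind_{z\perp\omega}\big(F(\omega\cup z)-F(\omega)\big)$. Let $F_t(\omega):=\sum_ih(z_i(t))$. We compute the mean of $D_zF_t$, allowing a weight $\Theta$ which will give the Gaussian limit.

\begin{prop}\label{response}
Let $t\leq T$, $|h|\leq1$ and $|g|+|\nabla_xg|\leq w$. Let $|\Theta|\leq1$ and $\Theta_s(\omega):=\Theta(\omega_{-s})$. Assume that $|D_z\Theta_s(\omega)|\leq\kappa$ for $s\in[0,t]$, whenever $\omega$ and $\omega\cup z$ are good. Then
\[
\Big|\E\Big[\Theta\int g(z)\,D_zF_t\,M(v)\,dz\Big]-\E[\Theta]\,\langle h,\Sg(t)g\rangle\Big|\leq(\e+\kappa)\A .
\]
\end{prop}

\subsection{Duality formula}
\begin{proof}[Proof of Proposition \ref{response}]
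Let $\pi$ be the projection of $\R$ onto $[-6n_*,6n_*]$, and
\[
f_s(z):=\E\big[\Theta_s\,\pi(D_zF_{t-s})\big].
\]
We have $|D_zF_{t-s}|\leq2n_*$ when $\omega$ and $\omega\cup z$ are good, and $|D_zF_{t-s}|\leq2\N+1$ always. So the first expectation in the statement equals $\langle g,f_0\rangle$, up to a negligible error. Also $f_t=h\,(\E[\Theta]+O(\lambda\e))$. It is thus enough to compare $\langle g,f_0\rangle$ with $\langle\bg_t,f_t\rangle$.

Fix $z$ and $\omega$, and consider $\psi(s):=\pi\big(D_{z^s}F_{t-s}(\omega_s)\big)$. This function is constant between contacts. Indeed, either it vanishes, or $z^s\perp\omega_s$ and $\omega_s\cup z^s$ is a true trajectory. At a contact with $z_*$, it jumps only if $z^s\perp\omega_s\setminus z_*$. The jump is then
\[
\mp\,\pi\big(F_{t-s}(\omega_s\cup z^s)-F_{t-s}(\omega_s)\big),
\]
with the sign $-$ for an incoming pair and $+$ for an outgoing one.

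Write the increment of $\Theta(\omega)\bg_s(z^s)\psi(s)$ over $[0,t]$, and integrate it against $M\,dz\,d\PP$. Lemmas \ref{contact} and \ref{semi} give
\begin{equation}\label{dual}
\langle\bg_t,f_t\rangle-\langle g,f_0\rangle=\lambda\int_0^t\big(\langle\LL\bg_s,f_s\rangle-J_s\big)\,ds+O(\e\A),
\end{equation}
where, with $z_*=(x+\e\eta,v_*)$,
\begin{align*}
J_s&:=\int\bg_s(z)\,G_s(z,z_*)\,\big((v-v_*)\cdot\eta\big)M(v)M(v_*)\,d\eta\,dv_*\,dz,\\
G_s(z,z_*)&:=\E\Big[\ind_{\{z,z_*\}\perp\omega}\,\Theta_s(\omega\cup z_*)\,\pi\big(F_{t-s}(\omega\cup\{z,z_*\})-F_{t-s}(\omega\cup z_*)\big)\Big].
\end{align*}

Fast pairs contribute $O(\e\A)$. On slow pairs the integrand $\bg_sG_s$ is bounded by $\A$. For an outgoing pair which does not interfere, Lemma \ref{add} shows that the argument of $\pi$ is $D_zF_{t-s}$. For an incoming pair, suppose that $\e\tau<t-s$, that the collision is clean, and that $z'$ and $z_*'$ do not interfere in $\omega_{\e\tau}$. Then the same lemma shows that the argument of $\pi$ is
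\[
D_{\hat z}F_{t-s}+D_{\hat z_*}F_{t-s}-D_{z_*}F_{t-s}.
\]
By \eqref{tau}, \eqref{clean} and Proposition \ref{reco}, the exceptions contribute $O(\e\A)$ to \eqref{dual}.

Up to a negligible error, $\omega$ and its unions with any one of $z,z_*,\hat z,\hat z_*$ are good; for the last two we use the invariance of $\Sigma$. Each difference is then at most $2n_*$ in absolute value, so $\pi$ has no effect. We can also replace $\Theta_s(\omega\cup z_*)$ by $\Theta_s(\omega)$, at a cost $\kappa\A$. Each condition of the form $z\perp\omega$ fails with probability $O(\lambda\e)$. Thus, with a total error $(\e+\kappa)\A$, we may replace $G_s$ by $f_s(z)$ on outgoing pairs, and by $f_s(\hat z)+f_s(\hat z_*)-f_s(z_*)$ on incoming pairs.

In each of the last three terms, translate the variable $x$ so that $f_s$ is evaluated at position $x$. This moves the argument of $\bg_s$ by at most $C\e V(1+\tau)$. By Lemma \ref{semi} and \eqref{tau}, it costs $\e\A$. After putting back the fast pairs, $J_s$ has been replaced by
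\[
\int\bg_s(x,v)\big(f_s(x,v')+f_s(x,v_*')-f_s(x,v_*)-f_s(x,v)\big)\,dx\,d\Sigma=\langle\LL\bg_s,f_s\rangle,
\]
by \eqref{sym}. The two terms in the integral in \eqref{dual} cancel.
\end{proof}

\subsection{Convergence of the covariance}
\begin{proof}[Proof of Theorem \ref{quant}{\rm(i)}]
Let $|h|\leq1$, and put $\mathcal E_t(g):=\E[\zeta^t_\e(h)\zeta^0_\e(g)]-\langle h,\Sg(t)g\rangle$.

Assume first that $|g|+|\nabla_xg|\leq w$ and that $\int g(x,v)M(v)\,dv=0$ for every $x$. Group the particles into molecules and apply \eqref{palm}:
\[
\E\big[\zeta^t_\e(h)\zeta^0_\e(g)\big]=\frac1\mu\sum_{k\geq1}\int_{\text{molecules}}\nu_k(dY)\sum_{z\in Y}g(z)\;\E\Big[\ind_{Y\perp\omega}\big(F_t(\omega\cup Y)-F_t(\omega)\big)\Big].
\]
The subtracted term vanishes after integration over the velocities of $Y$. By \eqref{mol} and Proposition \ref{apriori}, the terms $k\geq2$ sum to $O(\e\A)$. The term $k=1$ is given by Proposition \ref{response} with $\Theta=1$. Hence $|\mathcal E_t(g)|\leq\e\A$.

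A general $g$ is the sum of a function with zero mean in $v$ and a function $a(x)$. For the latter, $\zeta_\e^{-t}(a)=\zeta_\e^0(a)-\int_0^t\zeta_\e^{-s}(v\cdot\nabla a)\,ds$ and $\Sg(t)a=a-\int_0^t\Sg(s)(v\cdot\nabla a)\,ds$. By stationarity,
\[
\mathcal E_t(a)=\mathcal E_0(a)-\int_0^t\mathcal E_s(v\cdot\nabla a)\,ds .
\]
The first term is bounded by \eqref{static}, and the second by the previous case.
\end{proof}

\subsection{Gaussian limit}
Fix $h_j\in C^2_b(\mathbb D)$ and $t_j\in[0,T]$. Let $X=\sum_j\zeta_\e^{t_j}(h_j)$ and $\varphi(u)=\E e^{iuX}$. We claim that, for bounded $u$,
\begin{equation}\label{stein}
\varphi'(u)=-u\,\E[X^2]\,\varphi(u)+O(\sqrt\e\,\A).
\end{equation}

For bounded $g$, define
\[
\xi(g):=\mu^{-1/2}\Big(\sum_{\text{monomers }z}g(z)-\mu\int\ind_{z\perp\omega}\,g\,M\,dz\Big).
\]
By \eqref{palm},
\begin{equation}\label{ibp}
\E[\xi(g)F]=\sqrt\mu\;\E\int g\,D_zF\,M\,dz .
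\end{equation}
For $z\perp\omega$, both $\sqrt\mu D_z\xi(g)$ and $\sqrt\mu D_z\zeta_\e^0(g)$ equal $g(z)+O(\lambda\e)$. So $\E[\xi(g)^2]$ and $\E[\xi(g)\zeta^0_\e(g)]$ equal $\|g\|^2+O(\lambda\e)$. With \eqref{static}, this gives $\E|\xi(g)-\zeta_\e^0(g)|^2=O(\lambda\e)$.

We have $\varphi'(u)=i\sum_j\E[\zeta_\e^{t_j}(h_j)e^{iuX}]$. In the $j$-th term, take $t_j$ as the origin of time, replace the field by $\xi(h_j)$, and apply \eqref{ibp}. On good configurations, $|D_zX|\leq\A/\sqrt\mu\leq\sqrt\e\,\A$. A Taylor expansion therefore gives
\[
\E\big[\zeta_\e^{t_j}(h_j)e^{iuX}\big]=iu\,\E\Big[e^{iuX}\int h_j\,\sqrt\mu\,D_zX\,M\,dz\Big]+O(\sqrt\e\,\A).
\]
Apply Proposition \ref{response} to each term of $X$, with $\Theta=e^{iuX}$ and $\kappa=O(\sqrt\e\,\A)$. For the terms with times earlier than $t_j$, reverse the velocities first. The right-hand side becomes $iu\,c_j\varphi(u)+O(\sqrt\e\,\A)$, where $c_j$ does not depend on $\Theta$. The same argument with $\Theta=1$ gives $\E[\zeta_\e^{t_j}(h_j)X]=c_j+O(\sqrt\e\,\A)$. This proves \eqref{stein}.

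For $\lambda=1$ and fixed $T$ we have $\A=\e^{-o(1)}$. Theorem \ref{quant}(i) and \eqref{stein} then give Theorem \ref{main} under (F), for smooth test functions. It extends to $L^2_M$ by density, since $\E[\zeta_\e^t(h)^2]\leq C\|h\|^2$ by \eqref{static}.

\section{Potentials of infinite range}\label{sec:inf}

We now assume (I) and $\mu\e^{d-1}=1$. Constants may depend on $\Phi$, on $T$ and on the test functions. Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. For large $R$, put
\[
\Phi_R(x):=\chi(|x|/R)\,\Phi(x),\qquad\beta:=e^{-cR^p}.
\]
For $c$ small, $\Phi-\Phi_R$ and its gradient are bounded by $\beta e^{-c|x|}$. The potential $\Phi_R$ still satisfies the first inequality of \eqref{hypI}.

\subsection{Stability of a finite system}
The next lemma is written in microscopic units.

\begin{lemma}\label{stab}
For each $k$ there is $C_k$ with the following property. Let $A\geq1$ and $U(X)=\sum_{i<j}\Phi(x_i-x_j)$. Let $X$ solve $\ddot X=-\nabla U(X)$ in $\R^{dk}$, with energy at most $A$, on an interval of length at most $e^A$.

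{\rm(a)} The linearized flow between any two times has norm at most $e^{C_kA}$.

{\rm(b)} Let $\sigma\leq e^{-C_kA}$. A trajectory that starts within distance $\sigma$ of $(X,\dot X)$, and is subject to an additional force of size at most $\sigma$, stays within distance $\sigma e^{C_kA}$ of $(X,\dot X)$.
\end{lemma}

\begin{proof}
By \eqref{hypI}, $\Phi\geq c|x|^{-2}$ for $|x|\leq1$. So the mutual distances are at least $c/\sqrt A$, and $|\nabla^3U|\leq CA^3$ within distance $c/\sqrt A$ of $X$. If (a) holds, Duhamel's formula bounds the maximal deviation $D$ by $e^{CA}(\sigma+D^2)$, as long as $D\leq c/\sqrt A$. A continuity argument then gives (b), with a larger constant.

We prove (a) by induction on $k$, the case $k=1$ being free motion. Work in the center of mass frame, with energy $E\leq A$. Write $X=\rho\,\mathbf e$ with $|\mathbf e|=1$. The inequality $-X\cdot\nabla U\geq2U$ gives
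\begin{equation}\label{virial}
\frac{d^2}{dt^2}\rho^2\geq4E,\qquad\rho\ddot\rho\geq\rho^2|\dot{\mathbf e}|^2+2U=2E-\dot\rho^2>0 .
\end{equation}
Let $r=(C'A)^{1/p}$, with $C'$ to be chosen.

By the first inequality, the set $\{\rho\leq r\}$ is an interval of length $\ell\leq2r/\sqrt E$. On it, $|\nabla^2U|\leq\kappa^2:=C(A+r^{2p-2})E$. The linearized flow there is bounded by $C(1+\kappa+e^A)e^{\kappa\ell}$. Since $p\geq2$, we have $\kappa\ell\leq C(r\sqrt A+r^p)=O(A)$, as required.

By the second inequality,
\[
\frac d{dt}\arcsin\frac{\dot\rho}{\sqrt{2E}}\geq\frac{\sqrt{2E-\dot\rho^2}}\rho\geq|\dot{\mathbf e}| .
\]
So the curve $\mathbf e$ has length at most $\pi$. Every centered configuration of norm $1$ splits into two nonempty groups at distance at least $k^{-3/2}$. Hence $\{\rho>r\}$ is a union of $O_k(1)$ intervals, on each of which two fixed groups stay at distance at least $c_kr$.

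On such an interval, the forces between the groups and their derivatives are at most $e^{-c_kC'A}$, with a smaller $c_k$. By (b) for fewer particles, each group stays within $e^{(C-c_kC')A}$ of an exact solution of its own equations, where $C$ does not depend on $C'$. The Hessian of $U$ thus differs from that of the decoupled motion by at most $e^{(C-c_kC')A}$. For $C'$ large, Duhamel's formula and (a) for the two groups bound the linearized flow by $e^{O(A)}$. Multiplying the bounds over the intervals proves (a).
\end{proof}

\subsection{The linearized equation without cutoff}
Let $\LL_R$ and $\Sg_R(t)$ be the collision operator and the semigroup of $\Phi_R$. By scaling, $\LL_R$ is $R^{d-1}$ times the operator of $\Phi_R(R\,\cdot)$. This last potential satisfies (F) with $B=0$, so Lemma \ref{semi} applies with $\lambda=R^{d-1}$.

\begin{lemma}\label{limit}
Under {\rm(I)}, equation \eqref{LB} with $\lambda=1$ has a unique solution, and $\Sg(t)$ is a contraction. For $g\in C^1_b$ and $t\leq T$, one has $\|\Sg(t)g-\Sg_R(t)g\|\leq Ce^{-cR^{p/2}}$.
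\end{lemma}

\begin{proof}
For either potential, the scattering trajectory satisfies $\frac{d^2}{dt^2}|q|^2\geq2|u|^2$, as in \eqref{virial}. The function $|q(t)|^2-|b+tu|^2$ is then convex and tends to $0$ at $-\infty$. Hence $|q(t)|\geq|b+tu|$ for all $t$. Integrating the force, we get
\[
|u|\,|u'-u|+|u|\,|u_R'-u|\leq Ce^{-c|b|^p}\qquad(|b|\geq1),
\]
where $u_R'$ is the final velocity for $\Phi_R$. In particular \eqref{defL} converges absolutely on test functions.

Let $A=R^{p/2}$, $|b|\leq R$ and $e^{-A/2}\leq|u|\leq\sqrt A$. For $|t|\geq R/|u|$, the force along both trajectories is at most $Ce^{-c|tu|^p}$. On the remaining interval, of length at most $e^A$, we use Lemma \ref{stab}(b). This gives $|u'-u_R'|\leq\beta e^{CA}$. For the other values of $u$ we use $|u'-u_R'|\leq2|u|$. Altogether,
\[
\int|u|\,|u'-u_R'|\,db\leq Ce^{-A/2}+CR^{d-1}|u|^2\ind_{|u|^2>A}.
\]
With the Gaussian weights, it follows that
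\begin{equation}\label{LLR}
\|(\LL-\LL_R)f\|\leq C_ke^{-cR^{p/2}}\,\|w^{-k}\nabla_vf\|_\infty .
\end{equation}

For $R'>R$, the difference $\Sg_R(t)g-\Sg_{R'}(t)g$ solves the equation of $\LL_{R'}$ with source $(\LL_R-\LL_{R'})\Sg_R(t)g$. By \eqref{LLR} and Lemma \ref{semi}, its norm is at most $Ce^{CR^{d-1}T-cR^{p/2}}$. Since $p/2>d-1$, the semigroups converge at the stated rate. Their limit is a contraction, and it solves \eqref{LB} by \eqref{LLR}. For uniqueness, test a solution with zero data against solutions of the adjoint equation for $\LL_R$, and let $R\to\infty$ using the same bound.
\end{proof}

\subsection{Insensitivity of the truncated dynamics}
Since $p>4(d-1)$, we can choose
\begin{equation}\label{choice}
R=L^a,\qquad\frac2p<a<\frac1{2(d-1)} .
\end{equation}
The gas with potential $\Phi_R(\cdot/\e)$ is a system of type (F), with length $\e'=R\e$ in place of $\e$, with $B=0$ and with $\lambda=R^{d-1}$. From now on $\PP$, $\omega_t$, $F_t$, $\zeta_\e^t$ and the molecules refer to this system. Note that its forces have range $\e'/2$, whereas molecules are defined with $\e'$. By \eqref{choice},
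\begin{equation}\label{scales}
\lambda TV=o(L),\qquad\A=\e^{-o(1)},\qquad|\log\beta|/L^2\to\infty .
\end{equation}

Choose $\sigma\in[\beta^{1/2},2\beta^{1/2}]$ with $1/\sigma$ an integer, and divide $\mathbb D$ into cubes of side $\sigma$. The \emph{cell} of a configuration is the product of the cubes containing its particles. Let $\bar F_t$ be the conditional expectation of $F_t$ given the cell.

\begin{prop}\label{cells}
For $h\in C^1_b$ and $t\leq T$, one has $\E|F_t-\bar F_t|^2\leq\mu\,\e^{1-o(1)}$.
\end{prop}

\begin{proof}
\emph{Step 1: the red particles form a short tree.} Say that $z\perp\omega$ has \emph{height at most $j$} up to time $t$ if the following holds in the flow of $\omega\cup z$ on $[0,t]$. The red particles are monomers, except during isolated slow binary collisions with white monomers. Moreover each line of descent, in the resulting binary tree, contains at most $j$ collisions. Let $r_t^j$ be the probability that $z\perp\omega$ and this fails, integrated against $M\,dz$. Put $r_t^{-1}=1$.

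Consider the first contact of $z$. Suppose that it is a clean slow collision with a monomer, that the outgoing particles do not interfere, and that each of them, added alone to the remaining gas, has height at most $j-1$. By Lemma \ref{add}, the molecules containing a red particle are then those of the two separate flows. So $z$ has height at most $j$. Lemma \ref{contact}, \eqref{clean} and Proposition \ref{reco} therefore give
\[
r_t^j\leq\e\A+C\lambda V\int_0^tr_s^{j-1}\,ds,\qquad\text{hence}\qquad r_T^j\leq\e\A+\frac{(C\lambda VT)^{j+1}}{(j+1)!}.
\]
For $J=\lceil L\rceil$, the last term is negligible by \eqref{scales}.

Call a particle of $\omega$ \emph{tame} if it is a monomer and has height at most $J$ up to time $T$, when seen as added to the other particles. By \eqref{palm} and \eqref{mol}, the expected number of particles that are not tame is at most $\mu\e\A$.

\emph{Step 2: moving a tame particle.} Move a tame particle inside its cube. As long as all displacements are smaller than $\e'/4$, particles in different molecules of the original trajectory do not interact. So white particles are not affected, red monomers move freely, and each collision remains a two-body motion.

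During a collision, both the original and the displaced pair solve the equations of $\Phi$ up to a force $C\beta$, in microscopic units. We compare both with an exact solution by Lemma \ref{stab}(b), with $A=CL$. Each generation then multiplies the bound on the displacement by at most $e^{CL}$. By \eqref{scales}, all displacements stay below $\sigma e^{CL^2}\leq\beta^{1/4}$. This closes the argument, and $F_t$ changes by at most $C\N\beta^{1/4}$.

\emph{Step 3: variance on a cell.} Since $\Phi_R\geq0$, we have $\E[2^\N e^{\HH/2}]\leq e^{C\mu}$. So, outside a negligible event, the cell contains a configuration with $\N+\HH\leq C\mu$. On such a cell $|\nabla\HH|\leq\e^{-C}$ by \eqref{hypI}, and $\HH$ oscillates by less than $1$. The conditional law is thus comparable with the uniform law, which is a product measure.

Let $\omega^i$ be $\omega$ with the $i$-th particle resampled uniformly in its cube. The Efron--Stein inequality gives, on these cells,
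\[
\operatorname{Var}(F_t\mid\text{cell})\leq C\sum_i\E\big[|F_t(\omega)-F_t(\omega^i)|^2\mid\text{cell}\big].
\]
The conditional law of $\omega^i$ is at most a constant times that of $\omega$. So the cases where $\omega$ or $\omega^i$ is not good give a negligible contribution. So do the tame particles, by Step 2. Every other term is at most $Cn_*^2$, by Proposition \ref{apriori}. Step 1 concludes the proof.
\end{proof}

\subsection{Removal of the truncation}
Let $\tilde\PP$ and $\tilde\omega_t$ be the Gibbs measure and the flow for the full potential $\Phi$. The two Hamiltonians differ by a quantity between $0$ and $C\N^2\beta$. Hence $d\tilde\PP/d\PP\leq2$, and $d\tilde\PP/d\PP-1$ is negligible in $L^2(\PP)$.

Fix $\alpha\in(0,1/2)$, and let $\delta=\e^{\alpha/2}$. We first compare the two flows on $[0,\delta]$. By \eqref{palm} and Lemma \ref{linked} with $\theta=\delta$, there are constants $k_0$ and $K$, depending on $\alpha$, such that the following holds with probability $1-O(\e^{20d})$. We have $\N\leq C\mu$, and each cluster of the truncated flow on $[0,\delta]$ has at most $k_0$ particles and energy at most $KL$. For the last point we use $\nu_k(\HH_k>KL)\leq(C\mu)^k\e^{K/2}$.

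On this event each cluster stays in a small ball, which we lift to $\R^d$. As long as the two flows are within distance $\e'/4$, the cluster solves, in both of them, the equations of the isolated system with potential $\Phi$, up to a force $C\mu\beta$. Lemma \ref{stab}(b), with $A=CL$, shows that the flows stay within distance $\beta e^{CL}\leq\beta^{3/4}$ on $[0,\delta]$.

For fixed $r\leq\delta$, the probability that some particle of $\omega_r$ is within distance $\beta^{3/4}$ of the boundary of its cube is at most $C\mu\beta^{1/4}$. So $\omega_r$ and $\tilde\omega_r$ lie in the same cell, except with probability $O(\e^{20d})$. When $\omega$ has law $\tilde\PP$, both have a law bounded by $2\PP$. Since $\bar F_s$ is constant on cells, Proposition \ref{cells} gives
\begin{equation}\label{step}
\big\|F_s(\tilde\omega_r)-F_s(\omega_r)\big\|_{L^2(\tilde\PP)}\leq\sqrt\mu\;\e^{1/2-o(1)},\qquad s\leq T,\quad r\leq\delta .
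\end{equation}

Now write $t=nr$, with $r\leq\delta$ and $n\leq T/\delta+1$. Then
\[
F_0(\tilde\omega_t)-F_t(\omega)=\sum_{j=0}^{n-1}\Big(F_{t-(j+1)r}(\tilde\omega_{(j+1)r})-F_{t-jr}(\tilde\omega_{jr})\Big).
\]
The measure $\tilde\PP$ is stationary for the full flow. So each term has the law of the difference in \eqref{step}, with $s=t-(j+1)r$. Therefore, uniformly in $t\leq T$,
\begin{equation}\label{final}
\mu^{-1/2}\big\|F_0(\tilde\omega_t)-F_0(\omega_t)\big\|_{L^2(\tilde\PP)}=O(\e^{1/2-\alpha}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{quant}{\rm(ii)} and of Theorem \ref{main} under {\rm(I)}]
Let the test functions be in $C^2_b$. By \eqref{final}, the fluctuation fields of the two systems differ by $O(\e^{1/2-\alpha})$ in $L^2(\tilde\PP)$. Replacing $\tilde\PP$ by $\PP$ has a negligible effect on their means, covariances and characteristic functions. By Theorem \ref{quant}(i) and \eqref{scales}, the covariance of the truncated system is $\langle h,\Sg_R(t)g\rangle+O(\e^{1-o(1)})$. By Lemma \ref{limit} and $ap/2>1$, replacing $\Sg_R$ by $\Sg$ gives a negligible error. This proves Theorem \ref{quant}(ii).

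Estimate \eqref{stein} holds for the truncated system with $\A=\e^{-o(1)}$, and it gives the Gaussian limit. The extension to $L^2_M$ follows from \eqref{static}, as before.
\end{proof}

\end{document}
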